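\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Mrep}{\mathcal M_{\mathrm{rep}}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\linspan}{\operatorname{span}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
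\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Projections onto Lipschitz-free spaces]{Lipschitz-free spaces over subsets of Banach spaces and optimal projections from the bidual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least norm of a projection from the bidual onto the Lipschitz-free space over an arbitrary convex subset of a Banach space. It is the supremum of the relative projection constants of the finite-dimensional subspaces of the space which the set generates. This removes separability and openness from the theorem of C\'uth and Kalenda and gives it an exact quantitative form. The upper estimate holds for all weakly closed sets. It does not hold for all open sets: every infinite-dimensional Banach space contains a bounded open star-shaped set whose free space is not even a Lipschitz retract of its bidual. The construction also yields a compact subset of $\ell_2$ whose free space fails the approximation property, and a separable Banach space which is not a Lipschitz retract of its bidual.
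\end{abstract}
\maketitle

\section{Introduction and main results}

The Lipschitz-free space $\F(M)$ turns Lipschitz maps on a metric space $M$ into linear operators. Following Godefroy and Kalton~\cite{GK}, it has become a standard link between the linear and the nonlinear theory of Banach spaces. Our subject is the existence, and the size, of projections from $\F(M)^{**}$ onto $\F(M)$. Interest in such projections arose from the Lipschitz classification of $\ell_1$; see \cite[Problem~16]{GLZ}.

C\'uth, Kalenda and Kaplick\'y~\cite{CKK} constructed such a projection when $M$ is a finite-dimensional normed space. Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht~\cite{BGLMPS} showed that its norm can be taken at most $C$ if every subspace is $C$-complemented. The first infinite-dimensional Banach spaces were treated by C\'uth and Kalenda~\cite{CK}. For a nonempty open convex subset $\Omega$ of a separable Banach space $X$, they proved that $\F(\Omega)$ is complemented in its bidual exactly when $X$ is isomorphic to a Hilbert space, and they settled when the projection can have norm one.

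Three questions remain after their work. The first concerns nonseparable Hilbert spaces, which are left aside in \cite[Remark~1.1]{CK}. The second is the best constant: in infinite dimension, the upper estimate given by \cite{CK} is the Banach--Mazur distance to a Hilbert space, whereas the lower one is a projection constant. The third is whether openness and convexity are needed. We answer all three.

For a closed subspace $V$ of a Banach space $X$, let $\lambda(V,X)$ be the infimum of the norms of projections of $X$ onto $V$, with $\inf\emptyset=\infty$. Put
\[
 \Lambda(X)=\sup\{\lambda(V,X):\dim V<\infty\},\qquad
 \kappa(M)=\lambda(\F(M),\F(M)^{**}).
\]

\begin{thmx}\label{thm:convex}
Let $X$ be a nonzero Banach space and let $M\subset X$ be a convex set such that $\linspan(M-M)$ is dense in $X$. Then
\[
 \kappa(M)=\Lambda(X),
\]
and if this number is finite, there is a projection of exactly this norm. In particular:
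\begin{enumerate}[$(a)$]
\item $\F(M)$ is complemented in its bidual precisely when $X$ is isomorphic to a Hilbert space;
\item $\F(M)$ is $1$-complemented in its bidual precisely when $X$ is a Hilbert space or $\dim X\le2$.
\end{enumerate}
\end{thmx}

The density assumption only identifies the relevant space $X$. After a translation, the theorem applies to every convex set with more than one point.

The lower estimate $\kappa(M)\ge\Lambda(X)$ is proved in \cite{CK} for all sets with nonempty interior, so one might expect equality for all open sets. This is true in finite dimension, by Theorem~\ref{thm:weak} below. The next result shows that it fails in $\ell_2$, and that in Theorem~\ref{thm:convex} convex sets cannot be replaced by star-shaped ones.

\begin{thmx}\label{thm:star}
Every infinite-dimensional Banach space contains a bounded open star-shaped set $\Omega$ and a countable bounded closed discrete set $M$ such that neither $\F(\Omega)$ nor $\F(M)$ is a Lipschitz retract of its bidual. In particular, neither is complemented in its bidual.
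\end{thmx}

The space $\F(M)$ in this theorem is separable. The question whether every Banach space is a Lipschitz retract of its bidual goes back to Lindenstrauss~\cite{Lin}. Kalton~\cite{Kal} found a nonseparable counterexample, and to our knowledge the separable case was open. The closest earlier example we know is due to Smith \cite[Theorem~1.11]{Smith}. It is a countable complete discrete metric space whose free space fails the bounded approximation property and is not isomorphic to a dual space. A uniformly discrete space whose free space fails the bounded approximation property was announced in \cite{OAI}.

Each of the two theorems rests on a further result. The one behind Theorem~\ref{thm:convex} uses no convexity.

\begin{thmx}\label{thm:weak}
Let $X$ be a nonzero Banach space with $\Lambda(X)<\infty$. Let $M\subset X$ be a nonempty set whose intersection with every closed ball is weakly closed. Then $\F(M)$ is $\Lambda(X)$-complemented in its bidual.
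\end{thmx}

Thus the free space over any weakly closed subset of any Hilbert space is $1$-complemented in its bidual. Theorem~\ref{thm:weak} is proved in Sections~\ref{sec:rep} and~\ref{sec:weak}. We keep the scheme of \cite{CKK,CK}, in which vector measures are projected onto those that represent elements of the free space. The Gaussian representation used in \cite{CK} is replaced by a decomposition of functionals which needs only weak compactness. Orthogonal projections are replaced by a weak limit of fields of finite-rank projections.

Theorem~\ref{thm:star} is deduced in Section~\ref{sec:star} from a result on the approximation property (AP).

\begin{thmx}\label{thm:AP}
Every infinite-dimensional Banach space contains a compact set $L$ such that $\F(L)$ fails the AP.
\end{thmx}

Compact sets with this property were found by Godefroy and Ozawa~\cite{GO} and by H\'ajek, Lancien and Perneck\'a~\cite{HLP} inside Banach spaces which themselves fail the AP. Theorem~\ref{thm:AP} is proved in Section~\ref{sec:AP}. We first obtain an example with a snowflaked metric, and then move it into the given space by a random embedding.

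We close the introduction by deriving the main theorem from Theorem~\ref{thm:weak} and the lower estimate of \cite{CK}, which is recalled in Proposition~\ref{prop:lower}.

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
The norm closure of $M$ is weakly closed and has the same free space. So if $\Lambda(X)<\infty$, Theorem~\ref{thm:weak} gives a projection of norm at most $\Lambda(X)$.

For the converse, let $V\subset E\subset X$ be nonzero finite-dimensional subspaces and let $0<\varepsilon<1$. By perturbing a basis of $E$ we get a linear map $T:E\to\linspan(M-M)$ with $\norm{Tx-x}\le\varepsilon\norm x$. There is a finite set $F\subset M$ with $TE\subset\linspan(F-F)$. The convex hull of $F$ has nonempty interior in its affine hull, so $M$ contains a translate of a ball of $TE$. By Proposition~\ref{prop:lower},
\[
 \lambda(V,E)\le\frac{1+\varepsilon}{1-\varepsilon}\,\lambda(TV,TE)\le\frac{1+\varepsilon}{1-\varepsilon}\,\kappa(M).
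\]
Fact~\ref{fact:Lambda}$(i)$ now yields $\Lambda(X)\le\kappa(M)$. Assertions $(a)$ and $(b)$ follow from the other two parts of that fact.
\end{proof}

\begin{remark}
If the set in Theorem~\ref{thm:weak} has nonempty interior, the same argument gives $\kappa(M)=\Lambda(X)$. In particular, this equality holds for every subset with nonempty interior of a finite-dimensional space. Some assumption is needed for equality, as finite sets show.
\end{remark}

\section{Preliminaries}

We work over the reals. The open and closed unit balls of $X$ are $U_X$ and $B_X$, and $\norm f_{\Lip}$ is the Lipschitz constant of $f$.

\subsection{Lipschitz-free spaces}

Let $M$ be a metric space with base point $0$, and let $\Lip_0(M)$ be the space of Lipschitz functions vanishing at $0$. Then $\F(M)$ is the closed span in $\Lip_0(M)^*$ of the evaluations $\delta_M(x)$, and $\F(M)^*=\Lip_0(M)$. Bounded pointwise convergent nets in $\Lip_0(M)$ converge weak$^*$. A Lipschitz map $f$ from $M$ to a Banach space with $f(0)=0$ has a \emph{linearization}, the operator on $\F(M)$ of norm $\norm f_{\Lip}$ which sends $\delta_M(x)$ to $f(x)$. If $0\in N\subset M$, then $\F(N)\subset\F(M)$ isometrically, with equality if $N$ is dense. Up to isometry, $\F(M)$ is unchanged by moving the base point or rescaling the metric.

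If $\xi\in\F(M)^{**}$ and $f$ is any function which is Lipschitz on $M$, we write $\pair\xi f$ for $\pair\xi{f|_M-f(0)}$.

\subsection{Smooth cylindrical functions}

For a Banach space $X$, let $\A=\A(X)$ be the algebra of functions
\[
 \varphi(x)=g(x_1^*(x),\dots,x_m^*(x)),\qquad x\in X,
\]
where $x_j^*\in X^*$ and $g\in C^\infty(\R^m)$ is bounded together with each of its derivatives. For $\varphi\in\A$, the constant $\norm\varphi_{\Lip}=\sup_x\norm{\varphi'(x)}$ is always computed on the whole of $X$. The next lemma is a variant of \cite[Lemma~5.2]{CK}.

\begin{lemma}\label{lem:norming}
Let $0\in M\subset X$ and $0<\alpha\le1$, and give $M$ the metric $\norm{x-y}^\alpha$. Then for each $\zeta\in\F(M)$,
\[
 \norm\zeta=\sup\{\pair\zeta\varphi:\varphi\in\A,\ |\varphi(x)-\varphi(y)|\le\norm{x-y}^\alpha\text{ for all }x,y\in X\}.
\]
\end{lemma}

\begin{proof}
By density we may assume that $\zeta\in\F(F)$ with $F\ni0$ finite. Choose $f\in B_{\Lip_0(F)}$ with $\pair\zeta f=\norm\zeta$. The Hahn--Banach theorem gives a linear contraction $T:X\to\ell_\infty^m$ which is isometric on $F$. Extend $f\circ(T|_F)^{-1}$ to a bounded function on $\ell_\infty^m$ which is $1$-Lipschitz for the metric $\norm{x-y}_\infty^\alpha$. Let $g$ be its convolution with a smooth probability density of small support. Then $\varphi=g\circ T$ is admissible in the supremum and is as close to $f$ on $F$ as we wish.
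\end{proof}

\subsection{Measures on weakly compact sets}

A finite nonnegative measure on the norm-Borel sets is called \emph{tight} if it is carried by a countable union of norm-compact sets. We need a special case of a classical theorem of Phillips and Grothendieck.

\begin{fact}\label{fact:tight}
Let $K$ be a weakly compact subset of a reflexive space $Z$. Then every finite nonnegative Radon measure $\sigma$ on $(K,w)$ extends to a tight measure.
\end{fact}

\begin{proof}
The restriction operator $R:Z^*\to L^1(\sigma)$ is compact, by weak sequential compactness of $B_{Z^*}$ and dominated convergence. Hence the closure $Z_0\subset Z$ of the range of $R^*$ is separable. Each element of $Z_0^\perp=\ker R$ vanishes on $\supp\sigma$, so $\supp\sigma\subset Z_0$. On the separable space $Z_0$ the weak and norm Borel sets coincide, and all finite Borel measures are tight.
\end{proof}

\subsection{Projection constants}

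\begin{fact}\label{fact:Lambda}
Let $X$ be a nonzero Banach space.
\begin{enumerate}[$(i)$]
\item If $\dim V<\infty$, then $\lambda(V,X)$ is attained and equals the supremum of $\lambda(V,E)$ over finite-dimensional $E$ with $V\subset E\subset X$.
\item $\Lambda(X)<\infty$ if and only if $X$ is isomorphic to a Hilbert space.
\item $\Lambda(X)=1$ if and only if $X$ is a Hilbert space or $\dim X\le2$.
\end{enumerate}
\end{fact}

For $(i)$ see \cite[Lemma~8.1]{CK}. Assertion $(ii)$ is the theorem of Lindenstrauss and Tzafriri~\cite{LT71}. In view of $(i)$, assertion $(iii)$ is Kakutani's theorem~\cite{Kak}. The following estimate is due to C\'uth and Kalenda; we extract it in the form we need.

\begin{proposition}\label{prop:lower}
Let $V\subset E$ be nonzero finite-dimensional subspaces of a Banach space $X$. If $M\subset X$ contains $x_0+rU_E$ for some $x_0\in X$ and $r>0$, then $\lambda(V,E)\le\kappa(M)$.
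\end{proposition}

\begin{proof}
We may assume that $U_E\subset M$. Let $\gamma$ be the normalized restriction to $U_V$ of a nondegenerate Gaussian measure on $V$. Consider the operator $S:L^1(\gamma;V)\to\F(U_V)$ from \cite{CK}, given by $\pair{Sg}f=\int\pair{f'}g\,d\gamma$. By \cite[Proposition~8.3]{CK}, it extends to a linear contraction $J:L^1(\gamma;E)\to\F(U_E)^{**}\subset\F(M)^{**}$. By \cite[Proposition~9.1]{CK}, every bounded linear extension $L^1(\gamma;E)\to\F(X)$ of $S$ has norm at least $\lambda(V,E)$. If $Q$ projects $\F(M)^{**}$ onto $\F(M)$, then $QJ$ is such an extension.
\end{proof}

\subsection{The approximation property}

A Banach space has the AP if its identity can be approximated by finite-rank operators uniformly on compact sets. The AP passes to complemented subspaces. We use two classical results, due to Grothendieck \cite[Theorem~1.e.4]{LT} and to Davie \cite{Davie} (see \cite[Theorem~2.d.3]{LT}), respectively.

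\begin{fact}\label{fact:trace}
Let $Z$ have the AP, and let $z_i\in Z$, $z_i^*\in Z^*$ satisfy $\sum_i\norm{z_i^*}\norm{z_i}<\infty$. If $\sum_iz_i^*(z)z_i=0$ for all $z\in Z$, then $\sum_iz_i^*(z_i)=0$.
\end{fact}

\begin{fact}\label{fact:Davie}
There is a real matrix $A=(a_{ij})_{i,j\in\N}$ such that $A^2=0$, $\sum_ia_{ii}\ne0$, and $\sum_i(\sup_j|a_{ij}|)^r<\infty$ for every $r>2/3$.
\end{fact}

A complex matrix with these properties gives a real one: multiply it by a scalar to make the trace real, and replace each entry by the corresponding real $2\times2$ block.

\section{Representable measures}\label{sec:rep}

In this section and the next, $X$ and $M$ are as in Theorem~\ref{thm:weak}, and $\Lambda=\Lambda(X)\ge1$. We assume that $0\in M$. The space $X$ is reflexive by Fact~\ref{fact:Lambda}, so the sets $M_n=M\cap nB_X$ are weakly compact.

Let $\M$ be the space of $X$-valued measures $\mu=g\nu$, where $\nu$ is a tight measure on $M$ and $g\in L^1(\nu;X)$. It carries the variation norm $\norm\mu=\norm g_1$. Put
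\[
 \theta_\mu(\varphi)=\int_M\pair{\varphi'(x)}{g(x)}\,d\nu(x),\qquad\varphi\in\A.
\]
As in \cite[Section~6]{CK}, we call $\mu$ \emph{representable} if there is $q\mu\in\F(M)$ with $\pair{q\mu}\varphi=\theta_\mu(\varphi)$ for all $\varphi\in\A$. By Lemma~\ref{lem:norming}, $q\mu$ is unique and $\norm{q\mu}\le\norm\mu$. Hence the representable measures form a closed subspace $\Mrep$ of $\M$, and $q:\Mrep\to\F(M)$ is a linear contraction. Our goal in this section is to show that $\Mrep$ is $\Lambda$-complemented in $\M$.

Call a net $(\varphi_i)$ in $\A$ \emph{null} if $\sup_i\norm{\varphi_i}_{\Lip}<\infty$ and $\varphi_i\to0$ pointwise on $M$. Such a net tends to zero uniformly on norm-compact subsets of $M$.

\begin{lemma}\label{lem:null}
A measure $\mu\in\M$ is representable if and only if $\theta_\mu(\varphi_i)\to0$ for every null net $(\varphi_i)$.
\end{lemma}

\begin{proof}
Necessity holds because $\varphi_i|_M-\varphi_i(0)\to0$ weak$^*$ in $\Lip_0(M)$.

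For sufficiency, give $\A_0=\{\varphi\in\A:\varphi(0)=0\}$ the norm $\norm\cdot_{\Lip}$. By Lemma~\ref{lem:norming}, $\F(M)$ is a closed subspace of $\A_0^*$. If $\mu$ is not representable, then $\dist(\theta_\mu,\F(M))>c$ for some $c>0$. For a finite set $F\subset M$, the norm of $\theta_\mu$ on $\{\varphi\in\A_0:\varphi|_F=0\}$ equals its distance to $\linspan\delta_M(F)$. So there is $\varphi_F$ in the unit ball of $\A_0$ with $\varphi_F|_F=0$ and $\theta_\mu(\varphi_F)>c$. The net $(\varphi_F)$ is null, so the condition fails.
\end{proof}

The next statement corresponds to \cite[Proposition~6.3]{CK}. The preceding criterion lets us prove it for unbounded $M$ as well.

\begin{proposition}\label{prop:module}
If $\mu=g\nu$ is representable and $h\in L^\infty(\nu)$, then $h\mu$ is representable.
\end{proposition}

\begin{proof}
Suppose first that $h\in\A$, and let $(\varphi_i)$ be a null net. Fix $\tau\in C_c^\infty(\R)$ with $\tau(t)=t$ on $[-1,1]$ and put $\psi_i=\tau\circ\varphi_i$. The functions $\psi_i$ are uniformly bounded, so both $(\psi_i)$ and $(h\psi_i)$ are null nets. On any norm-compact subset of $M$ we eventually have $\psi_i'=\varphi_i'$. Since the variation $|\mu|$ is tight, it follows that $\theta_{h\mu}(\varphi_i-\psi_i)\to0$. By the product rule,
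\[
 \theta_{h\mu}(\psi_i)=\theta_\mu(h\psi_i)-\int_M\psi_i\pair{h'}g\,d\nu.
\]
The first term tends to zero by Lemma~\ref{lem:null}, and the second by tightness. Thus $h\mu$ is representable, again by Lemma~\ref{lem:null}.

Since $\Mrep$ is closed, it remains to approximate a bounded Borel function $h$ by elements of $\A$ in $L^1(|\mu|)$. By Lusin's theorem, $h$ is continuous on a compact set carrying almost all of $|\mu|$. On that set it is a uniform limit of elements of $\A$, by the Stone--Weierstrass theorem. Composition with a fixed smooth truncation makes the approximants uniformly bounded on $X$, which finishes the proof.
\end{proof}

The constant $\Lambda$ enters through the following proposition. In finite dimension, a Borel choice of projections is used for the same purpose in \cite{BGLMPS}.

\begin{proposition}\label{prop:fibres}
Let $\nu$ be a tight measure on $M$. Let $N\subset L^1(\nu;X)$ be a closed subspace which is stable under multiplication by $L^\infty(\nu)$. Then $N$ is $\Lambda$-complemented in $L^1(\nu;X)$.
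\end{proposition}

\begin{proof}
{\bf Step 1.} For a finite set $G=\{g_1,\dots,g_n\}\subset N$ and $0<\varepsilon<1$, there is a linear map $T_{G,\varepsilon}:L^1(\nu;X)\to N$ which fixes each element of $G$ and satisfies $\norm{T_{G,\varepsilon}g(x)}\le(\Lambda+\varepsilon)\norm{g(x)}$ almost everywhere.

\smallskip

Fix separably valued Borel representatives of the $g_i$, and let $V(x)$ be the span of $g_1(x),\dots,g_n(x)$. We choose projections $\pi(x)$ of $X$ onto $V(x)$ as follows. Split $M$ into finitely many Borel sets, on each of which a fixed subfamily of $G$ gives a basis of $V(x)$. Consider one such set, and let the subfamily be $g_1,\dots,g_k$. If $k=0$, put $\pi(x)=0$.

Otherwise, let $v=(v_1,\dots,v_k)\in X^k$ be linearly independent. There are functionals $v_i^*$ biorthogonal to $v$ with $\norm{\sum_iv_i^*\otimes v_i}\le\Lambda$. For $w$ near $v$ the matrix $(v_i^*(w_j))$ is invertible. Hence there are unique $w_1^*,\dots,w_k^*\in\linspan\{v_1^*,\dots,v_k^*\}$ biorthogonal to $w$, and they depend continuously on $w$. So for $w$ in some open neighbourhood of $v$, the operator $\sum_iw_i^*\otimes w_i$ is a projection onto the span of $w$ of norm at most $\Lambda+\varepsilon$. By separability, a sequence of such neighbourhoods covers the values of $(g_1,\dots,g_k)$ on our Borel set. Define $\pi(x)$ using the first one which contains $w=(g_1(x),\dots,g_k(x))$.

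Put $T_{G,\varepsilon}g(x)=\pi(x)g(x)$. This function has the form $\sum_{i\le n}a_ig_i$ with measurable scalar coefficients $a_i$, and it satisfies the required bound. Its product with the indicator of $\{\max_i|a_i|\le r\}$ belongs to $N$ for each $r$. By dominated convergence, $T_{G,\varepsilon}g\in N$. Clearly $T_{G,\varepsilon}g_i=g_i$.

\smallskip

{\bf Step 2.} Passing to the limit.

\smallskip

Fix $g\in L^1(\nu;X)$. All the functions $T_{G,\varepsilon}g$ lie in the image of one ball of the reflexive space $L^2(\norm{g(\cdot)}\nu;X)$ under the bounded operator $h\mapsto\norm{g(\cdot)}h$ into $L^1(\nu;X)$. So they form a relatively weakly compact set. Direct the pairs $(G,\varepsilon)$ by increasing $G$ and decreasing $\varepsilon$, and fix an ultrafilter containing all tails. Let $Tg$ be the weak limit of $T_{G,\varepsilon}g$ along it. Then $T$ is linear, takes values in $N$, fixes $N$ pointwise, and has norm at most $\Lambda$.
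\end{proof}

\begin{corollary}\label{cor:P}
There is a projection $P$ of $\M$ onto $\Mrep$ with $\norm P\le\Lambda$.
\end{corollary}

\begin{proof}
Let $(\nu_i)_{i\in I}$ be a maximal family of mutually singular tight probabilities on $M$. By the Lebesgue decomposition and the Radon--Nikod\'ym theorem, $(g_i)\mapsto\sum_ig_i\nu_i$ is an isometry of the $\ell_1$-sum of the spaces $L^1(\nu_i;X)$ onto $\M$. Each term $g_i\nu_i$ is the restriction of the sum to a Borel set. By Proposition~\ref{prop:module}, the closed subspace $\Mrep$ therefore corresponds to the $\ell_1$-sum of the spaces $N_i=\{g\in L^1(\nu_i;X):g\nu_i\in\Mrep\}$, and Proposition~\ref{prop:fibres} applies to each $N_i$. Take the direct sum of the resulting projections.
\end{proof}

\section{Complementability for weakly closed sets}\label{sec:weak}

We now attach to each $\xi\in\F(M)^{**}$ an element of $\F(M)$ and a vector measure. We use the transform of de Leeuw~\cite{dL} and, as in \cite{AP}, we discard the part of $\xi$ which lives at infinity. For this purpose put $\chi_n(x)=\min\{1,(2-\norm x/n)^+\}$.

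\begin{proposition}\label{prop:decomposition}
Let $\xi\in\F(M)^{**}$. The limit $\xi^\circ(\varphi)=\lim_n\pair\xi{\chi_n\varphi}$ exists for every $\varphi\in\A$. Moreover, there are $\zeta\in\F(M)$ and $\mu\in\M$ such that $\norm\zeta+\norm\mu\le\norm\xi$ and
\begin{equation}\label{eq:decomposition}
 \xi^\circ(\varphi)=\pair\zeta\varphi+\theta_\mu(\varphi),\qquad\varphi\in\A.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Existence of the limit.

\smallskip

Let $D=\{(x,y)\in M^2:x\ne y\}$ and $\Delta f(x,y)=(f(x)-f(y))/\norm{x-y}$. The map $\Delta$ embeds $\Lip_0(M)$ isometrically in $\ell_\infty(D)$. By the Hahn--Banach theorem there is a finitely additive signed measure $m$ on $D$ with $\norm m=\norm\xi$ and $\pair\xi f=\int\Delta f\,dm$ for all Lipschitz $f$.

Put $D_n=D\cap M_n^2$, so that $D_0=\emptyset$. The function $\Delta(\chi_n\varphi)$ equals $\Delta\varphi$ on $D_n$, and it is bounded by $\norm\varphi_{\Lip}+\norm\varphi_\infty$ everywhere. Outside $D_{3n}$ it is bounded by $\norm\varphi_\infty/n$. Indeed, if $\norm x>3n$, then $\chi_n(x)=0$, and either $\chi_n(y)=0$ or $\norm{x-y}>n$. The sequence $|m|(D_n)$ is nondecreasing and bounded, so $|m|(D_{3n}\setminus D_n)\to0$. Hence the limit exists and
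\[
 \xi^\circ(\varphi)=\sum_{n=1}^\infty\int_{D_n\setminus D_{n-1}}\Delta\varphi\,dm.
\]

{\bf Step 2.} Passage to a countably additive measure.

\smallskip

The set
\[
 Z_n=\{(x,y,v)\in M_n\times M_n\times B_X:x-y=tv\text{ for some }t\in[0,2n]\}
\]
is weakly compact in $X^3$, and $\iota(x,y)=(x,y,(x-y)/\norm{x-y})$ maps $D_n$ into $Z_n$. For $\varphi\in\A$ put
\[
 \widehat\varphi(x,y,v)=\int_0^1\pair{\varphi'(y+s(x-y))}v\,ds.
\]
This is a continuous function of finitely many linear functionals, so it is weakly continuous. Also $\widehat\varphi\circ\iota=\Delta\varphi$.

The functional $u\mapsto\int_{D_n\setminus D_{n-1}}u\circ\iota\,dm$ on $C(Z_n,w)$ is given by a signed Radon measure $\sigma_n$ of norm at most $|m|(D_n\setminus D_{n-1})$. By Fact~\ref{fact:tight}, we may regard $\sigma=\sum_n\sigma_n$ as a signed norm-Borel measure on $\bigcup_nZ_n$ with tight variation. It satisfies $\norm\sigma\le\norm\xi$ and $\xi^\circ(\varphi)=\int\widehat\varphi\,d\sigma$.

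\smallskip

{\bf Step 3.} Splitting along the diagonal.

\smallskip

Let $(x,y,v)\in Z_n$. If $x\ne y$, then $v$ is a positive multiple of $x-y$, so $\widehat\varphi(x,y,v)=\norm v\,\Delta\varphi(x,y)$. If $x=y$, then $\widehat\varphi(x,y,v)=\pair{\varphi'(x)}v$. Using Bochner integrals, define
\[
 \zeta=\int_{\{x\ne y\}}\norm v\,\frac{\delta_M(x)-\delta_M(y)}{\norm{x-y}}\,d\sigma,
 \qquad
 \mu(B)=\int_{\{x=y\in B\}}v\,d\sigma
\]
for Borel sets $B\subset M$. The integrals exist because $|\sigma|$ is tight and the integrands are norm continuous and of norm at most one.

The variation of $\mu$ is dominated by the tight measure $B\mapsto|\sigma|(\{x=y\in B\})$. Since $X$ has the Radon--Nikod\'ym property, $\mu\in\M$. We also get $\norm\zeta+\norm\mu\le\norm\sigma$. Finally, $\varphi'$ is a uniform limit of simple Borel functions, so $\theta_\mu(\varphi)=\int_{\{x=y\}}\pair{\varphi'(x)}v\,d\sigma$. This proves \eqref{eq:decomposition}.
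\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $P$ be the projection from Corollary~\ref{cor:P}. For $\xi\in\F(M)^{**}$, take any pair $(\zeta,\mu)$ satisfying \eqref{eq:decomposition} and put
\[
 Q\xi=\zeta+qP\mu.
\]
If $(\zeta_1,\mu_1)$ is another such pair, then $\mu-\mu_1$ is representable and $q(\mu-\mu_1)=\zeta_1-\zeta$. As $P$ fixes $\mu-\mu_1$, both pairs give the same value. So $Q$ is well defined, and it is linear because $\xi\mapsto\xi^\circ$ is. The pair from Proposition~\ref{prop:decomposition} gives $\norm{Q\xi}\le\norm\zeta+\Lambda\norm\mu\le\Lambda\norm\xi$.

For $\varphi\in\A$, the functions $\chi_n\varphi$ tend to $\varphi$ pointwise with bounded Lipschitz constants. Hence for $\xi\in\F(M)$ the pair $(\xi,0)$ satisfies \eqref{eq:decomposition}, and $Q\xi=\xi$.
\end{proof}

\section{Failure of the approximation property}\label{sec:AP}

This section proves Theorem~\ref{thm:AP}. It is independent of Sections~\ref{sec:rep} and~\ref{sec:weak}.

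\subsection{An example with a snowflaked metric}

Godefroy and Kalton \cite[Theorem~3.1]{GK} lift a separable Banach space into its free space by averaging directional derivatives. For a snowflaked metric this lifting need not be bounded. However, the rows of Davie's matrix decay fast enough to absorb the loss.

\begin{proposition}\label{prop:snowflake}
For every $0<\alpha<1$ there is a compact metric space $(K,d)$ such that $\F(K,d^\alpha)$ fails the AP.
\end{proposition}

\begin{proof}
{\bf Step 1.} The set $K$.

\smallskip

Take the matrix from Fact~\ref{fact:Davie}. Choose positive numbers $w_i\ge\sup_j|a_{ij}|$ with $\sum_iw_i^r<\infty$ for all $r>2/3$. Put $\varepsilon=\alpha/6$, $p=1/\varepsilon$ and $\beta=1/3+\varepsilon$. With $e_i^*$ denoting the coordinate functionals, define
\[
 y_i=(w_j^\varepsilon a_{ij})_{j\in\N}\in\ell_p,\qquad y_i^*=w_i^{-\varepsilon}e_i^*.
\]
Then $\norm{y_i}\le cw_i$, where $c=(\sum_jw_j)^\varepsilon$. In particular $\sum_i\norm{y_i^*}\norm{y_i}<\infty$. Let $Y$ be the closed span of the $y_i$. Since $y_i^*(y_k)=a_{ki}$ and $A^2=0$, we have
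\begin{equation}\label{eq:zero}
 \sum_iy_i^*(y)y_i=0
\end{equation}
for each $y=y_k$, and hence for all $y\in Y$.

Put $s_i=w_i^{\beta-1}$, so that $\norm{s_iy_i}\le cw_i^\beta$ and $\sum_i\norm{s_iy_i}^2<\infty$. Let $t_i$ be independent random variables, uniformly distributed on $[-\frac12,\frac12]$. As $\ell_p$ has type $2$, the series $G=\sum_it_is_iy_i$ converges in mean square in $Y$. The law of $G$ is tight, so there is a compact convex set $K\subset Y$ with $0\in K$ and $\mathbb P(G\in K)>0$. Let $d$ be the norm metric on $K$ and let $Z=\F(K,d^\alpha)$.

\smallskip

{\bf Step 2.} There are $\xi_i\in Z$ with $\norm{\xi_i}\le c^\alpha w_i^{1-\beta+\alpha\beta}$ such that, for every Lipschitz $C^1$ function $\varphi$ on $Y$,
\begin{equation}\label{eq:lift}
 \pair{\xi_i}\varphi=\E\bigl[\mathbf1_K(G)\pair{\varphi'(G)}{y_i}\bigr].
\end{equation}

The vector $G_i=G-t_is_iy_i$ is independent of $t_i$. The set of $t\in[-\frac12,\frac12]$ with $G_i+ts_iy_i\in K$ is either empty or an interval $[t^-,t^+]$. Its endpoints are semicontinuous functions of $G_i$, defined on a compact set, so they are measurable. Put
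\[
 \xi_i=s_i^{-1}\,\E\bigl[\delta_K(G_i+t^+s_iy_i)-\delta_K(G_i+t^-s_iy_i)\bigr],
\]
where the integrand is zero when the interval is empty. Then $\norm{\xi_i}\le s_i^{-1}\norm{s_iy_i}^\alpha$, which gives the stated bound. Moreover,
\[
 \pair{\xi_i}\varphi=\E\int_{-1/2}^{1/2}\mathbf1_K(G_i+ts_iy_i)\pair{\varphi'(G_i+ts_iy_i)}{y_i}\,dt,
\]
and this is \eqref{eq:lift} by independence.

\smallskip

{\bf Step 3.} Conclusion.

\smallskip

The function $f_i=y_i^*|_K$ belongs to $Z^*$ and has norm at most $(\diam K)^{1-\alpha}w_i^{-\varepsilon}$. Since
\[
 1-\beta+\alpha\beta-\varepsilon=\tfrac23+\alpha\varepsilon>\tfrac23,
\]
we get $\sum_i\norm{f_i}\norm{\xi_i}<\infty$. Let $x\in K$. By \eqref{eq:lift} and \eqref{eq:zero}, the vector $\sum_if_i(x)\xi_i$ annihilates $\A(Y)$, so it is zero by Lemma~\ref{lem:norming}. Thus $\sum_i\pair z{f_i}\xi_i=0$ for all $z\in Z$. On the other hand, \eqref{eq:lift} with $\varphi=y_i^*$ gives
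\[
 \sum_i\pair{\xi_i}{f_i}=\mathbb P(G\in K)\sum_ia_{ii}\ne0.
\]
By Fact~\ref{fact:trace}, $Z$ fails the AP.
\end{proof}

\subsection{A random embedding at one scale}

A snowflake of a compact metric space need not embed in a Hilbert space, so we send points to probability measures. That square-root snowflakes become embeddable after passing to measures is a phenomenon found by Andoni, Naor and Neiman~\cite{ANN}. We also need the supports of the measures to be separated. For this we use the $\mathbb Z/2$-homology cover of a graph, a device known from \cite{AGS}.

\begin{lemma}\label{lem:scale}
Let $(K,d)$ be a compact metric space. There are a finite subset $S$ of the unit sphere of a finite-dimensional Euclidean space and probabilities $(p_x)_{x\in K}$ on $S$ such that, for all $x,y\in K$:
\begin{enumerate}[$(i)$]
\item there are random vectors $u,v$ with laws $p_x,p_y$ and $\E\norm{u-v}\le2d(x,y)^{1/2}$;
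\item if $d(x,y)\ge1$, then $\dist(\supp p_x,\supp p_y)\ge\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} Random rounding to a finite set.

\smallskip

The distances to the points of a finite $\frac18$-net define a $1$-Lipschitz map $F:K\to\ell_\infty^m$ with $\norm{Fx-Fy}\ge d(x,y)-\frac14$. Let $W$ be a random vector with a smooth density $\rho$ supported in $\frac1{16}B_{\ell_\infty^m}$. Choose $0<\eta\le\frac1{16}$ with $\eta\sum_j\norm{\partial_j\rho}_1\le1$. Let $R:\R^m\to\eta\mathbb Z^m$ round each coordinate down, and let $r_x$ be the law of $R(Fx+W)$.

The measure $r_x$ is carried by the ball of radius $\frac18$ about $Fx$. So all the $r_x$ are carried by one finite set $N\subset\eta\mathbb Z^m$, and
\begin{equation}\label{eq:separated}
 \dist(\supp r_x,\supp r_y)\ge\tfrac12\quad\text{whenever }d(x,y)\ge1.
\end{equation}
If $f$ is $1$-Lipschitz on $\ell_\infty^m$, then $f\circ R=f+e$ with $|e|\le\eta$, and
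\[
 \E f(R(z+W))=\E f(z+W)+\int e(w)\rho(w-z)\,dw.
\]
Both terms on the right are $1$-Lipschitz in $z$, the second by the choice of $\eta$. By Kantorovich--Rubinstein duality, for $x,y\in K$ there are random points $a,b\in N$ with laws $r_x,r_y$ and
\begin{equation}\label{eq:coupling}
 \E\norm{a-b}\le2d(x,y).
\end{equation}

{\bf Step 2.} The cover.

\smallskip

Let $\mathcal G$ be the set of all graphs on the vertex set $N$, viewed as sets of edges and added by symmetric difference. For $c\in\mathcal G$ put $|c|=\sum_{\{a,b\}\in c}\norm{a-b}$. Fix $a_0\in N$. For $a\in N$, let $\mathcal G_a$ be the nonempty set of graphs whose set of vertices of odd degree is $\{a\}\triangle\{a_0\}$.

If $a\ne b$, adding the single edge $\{a,b\}$ is a bijection of $\mathcal G_a$ onto $\mathcal G_b$. For $c\in\mathcal G_a$ and $c'\in\mathcal G_b$, the only vertices of odd degree in $c+c'$ are $a$ and $b$. They must lie in the same component, so
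\begin{equation}\label{eq:path}
 |c+c'|\ge\norm{a-b}.
\end{equation}
The matrix $(e^{-|c+c'|})_{c,c'\in\mathcal G}$ is a tensor product, over all possible edges, of matrices $\left(\begin{smallmatrix}1&t\\t&1\end{smallmatrix}\right)$ with $0<t<1$. Hence it is positive definite. So there are unit vectors $u_c$ in a Euclidean space with
\[
 \norm{u_c-u_{c'}}^2=2-2e^{-|c+c'|}\le2|c+c'|.
\]

{\bf Step 3.} Conclusion.

\smallskip

Let $S=\{u_c:c\in\mathcal G\}$. Let $p_x$ be the law of $u_c$, where first $a$ is drawn from $r_x$ and then $c$ is drawn uniformly from $\mathcal G_a$. Assertion $(ii)$ follows from \eqref{eq:separated} and \eqref{eq:path}, since $2-2e^{-1/2}>\frac14$.

For $(i)$, take $a,b$ as in \eqref{eq:coupling} and then $c$ uniform in $\mathcal G_a$. Obtain $c'$ from $c$ by adding the edge $\{a,b\}$, with $c'=c$ if $a=b$. Then $u_c,u_{c'}$ have laws $p_x,p_y$, and
\[
 \E\norm{u_c-u_{c'}}\le\E\bigl[(2\norm{a-b})^{1/2}\bigr]\le2d(x,y)^{1/2}.\qedhere
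\]
\end{proof}

\subsection{Summation over scales and completion of the proof}

\begin{proposition}\label{prop:transfer}
Let $(K,d)$ be a compact metric space and let $0<\alpha<\frac12$. Every infinite-dimensional Banach space $X$ contains a compact set $L$ such that $\F(K,d^\alpha)$ is isomorphic to a complemented subspace of $\F(L)$.
\end{proposition}

\begin{proof}
We may assume that $\diam K\le1$. For $k\in\N$, apply Lemma~\ref{lem:scale} to $(K,2^kd)$. This gives a set $S_k$ in a Euclidean space $H_k$ and probabilities $p_x^k$.

By Dvoretzky's theorem and Mazur's construction of basic sequences, there are linear maps $I_k:H_k\to X$ with $\frac12\norm h\le\norm{I_kh}\le\norm h$ whose ranges form a Schauder decomposition of their closed span with constant at most $2$. Thus
\[
 \tfrac18\sup_k\norm{h_k}\le\Bigl\lVert\sum_kI_kh_k\Bigr\rVert\le\sum_k\norm{h_k}
\]
whenever the last sum is finite. Define a continuous map on the compact space $\prod_kS_k$ by
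\[
 e(u)=\sum_k2^{-\alpha k}I_ku_k.
\]
Put $\Sigma_x=\prod_k\supp p_x^k$ and $p_x=\bigotimes_kp_x^k$. Let $L$ be the closure of $\bigcup_{x\in K}e(\Sigma_x)$. It is compact.

Given $x\ne y$, choose $k\in\N$ with $2^{-k}\le d(x,y)\le2^{1-k}$. By Lemma~\ref{lem:scale}$(ii)$,
\[
 \norm{e(u)-e(v)}\ge\tfrac1{16}2^{-\alpha k}\ge\tfrac1{32}d(x,y)^\alpha,\qquad u\in\Sigma_x,\ v\in\Sigma_y.
\]
Hence there is a Lipschitz map $\pi:L\to(K,d^\alpha)$ which equals $x$ on $e(\Sigma_x)$. Choose the base point of $L$ in $\pi^{-1}(0)$, and let $\Pi:\F(L)\to\F(K,d^\alpha)$ be the linearization of $\delta_K\circ\pi$.

Put $s(x)=\int_{\Sigma_x}\delta_L(e(u))\,dp_x(u)\in\F(L)$, so that $\Pi s(x)=\delta_K(x)$. Couple $p_x$ and $p_y$ by the product of the couplings from Lemma~\ref{lem:scale}$(i)$. Since $\diam S_k\le2$, we obtain
\[
 \norm{s(x)-s(y)}\le2\sum_k2^{-\alpha k}\min\{1,(2^kd(x,y))^{1/2}\}\le C_\alpha\,d(x,y)^\alpha.
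\]
For the last inequality, split the sum where $2^kd(x,y)$ passes $1$; both parts are geometric because $0<\alpha<\frac12$. So the linearization of $s-s(0)$ is a bounded right inverse of $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
Combine Propositions~\ref{prop:snowflake} and~\ref{prop:transfer} with $\alpha=\frac13$.
\end{proof}

\section{Proof of Theorem~\ref{thm:star}}\label{sec:star}

We build $M$ from translates of finite subsets of the set $L$ of Theorem~\ref{thm:AP}. The space $\F(M)$ will have the AP, and a Lipschitz retraction from its bidual would pass the AP on to $\F(L)$. The underlying tension between the AP and uniform bounds is the one exploited by Figiel and Johnson~\cite{FJ}.

Let $X$ be infinite-dimensional. The statement is invariant under equivalent renorming, so we may write $X=X_1\oplus_\infty\R$.

\smallskip

{\bf Step 1.} The set $M$.

\smallskip

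Let $X_0\subset X_1$ be a closed subspace of infinite dimension and infinite codimension. Choose a compact set $L\subset X_0$ with $0\in L$ such that $\F(L)$ fails the AP. Let $0\in F_1\subset F_2\subset\cdots$ be finite subsets of $L$ whose union $F$ is dense in $L$. By Riesz's lemma in $X_1/X_0$, there are $u_n\in X_1$ with $\norm{u_n}\le2$ and $\dist(u_n-u_m,X_0)\ge1$ for $n\ne m$. Put
\[
 z_{k,n}=u_k+\frac{u_n}{8k},\qquad M_{k,n}=F_n+z_{k,n},\qquad M=\bigcup_{k,n\in\N}M_{k,n},
\]
with base point $z_{1,1}$. For $z=z_{k,n}-z_{k',n'}$ we have
\begin{equation}\label{eq:sheets}
\begin{aligned}
 &\dist(z,X_0)\ge\tfrac12,&&\norm z\le\tfrac92&&\text{if }k\ne k',\\
 &\dist(z,X_0)\ge\tfrac1{8k},&&\norm z\le\tfrac1{2k}&&\text{if }k=k',\ n\ne n'.
\end{aligned}
\end{equation}
So every Cauchy sequence in $M$ is eventually constant, and the countable bounded set $M$ is closed and discrete. In both cases $\norm z\le9\dist(z,X_0)$. Hence the map $\pi:M\to L$ given by $\pi(x+z_{k,n})=x$ is $10$-Lipschitz. Let $\Pi:\F(M)\to\F(L)$ be the linearization of $\delta_L\circ\pi$.

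\smallskip

{\bf Step 2.} $\F(M)$ has the AP.

\smallskip

Suppose that $N\subset M$ contains the base point and $\dist(N,M\setminus N)\ge\eta>0$. The map which fixes $N$ and sends $M\setminus N$ to the base point induces a projection onto $\F(N)$ of norm at most $1+\diam M/\eta$.

Let $R_j$ be this projection for $N=\bigcup_{k\le j,\,n\in\N}M_{k,n}$, and let $R_{j,l}$ be the one for the finite set $N=\bigcup_{k\le j,\,n\le l}M_{k,n}$. By \eqref{eq:sheets}, the sequence $(R_j)$ is bounded, so it tends pointwise to the identity. For fixed $j$, the sequence of finite-rank operators $(R_{j,l})_l$ is bounded and tends pointwise to $R_j$. Bounded pointwise convergence of operators is uniform on compact sets, and the claim follows.

\smallskip

{\bf Step 3.} $\F(M)$ is not a Lipschitz retract of $\F(M)^{**}$.

\smallskip

Suppose that $\rho:\F(M)^{**}\to\F(M)$ is a $C$-Lipschitz retraction. Fix a free ultrafilter $\mathcal U$ on $\N$. Each $x\in F$ lies in $F_n$ for all large $n$, so we can define
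\[
 J_k(x)=w^*\text{-}\lim_{n,\,\mathcal U}\delta_M(x+z_{k,n})\in\F(M)^{**},\qquad x\in F,\ k\in\N.
\]
The norm is weak$^*$ lower semicontinuous. Hence $J_k$ is $1$-Lipschitz, and \eqref{eq:sheets} gives
\[
 \norm{J_k(x)-\delta_M(x+z_{k,k})}\le\frac1{2k},\qquad x\in F_k.
\]
Since $\rho$ fixes $\delta_M(x+z_{k,k})$ and $\norm\Pi\le10$, it follows that
\[
 \norm{\Pi\rho J_k(x)-\delta_L(x)}\le\frac{5C}k,\qquad x\in F_k.
\]
Let $T_k:\F(L)=\F(F)\to\F(M)$ be the linearization of $\rho J_k-\rho J_k(0)$. Then $\norm{T_k}\le C$, and $\Pi T_k\delta_L(x)\to\delta_L(x)$ for each $x\in F$. So $\Pi T_k$ tends to the identity of $\F(L)$ uniformly on compact sets.

Given a compact set $W\subset\F(L)$, choose $k$ so that $\Pi T_k$ is close to the identity on $W$. By Step 2, there is a finite-rank operator $R$ on $\F(M)$ which is close to the identity on $T_kW$. Then the finite-rank operator $\Pi RT_k$ is close to the identity on $W$. Thus $\F(L)$ has the AP, a contradiction.

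\smallskip

{\bf Step 4.} The set $\Omega$.

\smallskip

Let $O\subset X_1$ be the union of the open balls with centres $x\in M$ and radii $\frac14\dist(x,M\setminus\{x\})$. The map $p:O\to M$ sending each ball to its centre is $2$-Lipschitz. The set
\[
 \Omega=\tfrac12U_X\cup\{(ty,t):y\in O,\ 0<t<2\}
\]
is bounded, open, and star-shaped about $0$. Define $\Psi:\Omega\to\F(M)$ by
\[
 \Psi(y,t)=\begin{cases}(2t-1)\,\delta_M(p(y/t)),&t>\frac12,\\0,&t\le\frac12.\end{cases}
\]
On the part where $t>\frac12$, it is a product of bounded Lipschitz maps. If $t'\le\frac12<t$, then $\norm{\Psi(y,t)}\le2(t-t')\diam M$. So $\Psi$ is Lipschitz, and it has a linearization $\widetilde\Psi:\F(\Omega)\to\F(M)$.

Let $B:\F(M)\to\F(\Omega)$ be the linearization of $x\mapsto\delta_\Omega(x,1)-\delta_\Omega(z_{1,1},1)$. Since $\Psi(x,1)=\delta_M(x)$ for $x\in M$, the operator $\widetilde\Psi B$ is the identity. If $\rho$ were a Lipschitz retraction of $\F(\Omega)^{**}$ onto $\F(\Omega)$, then $\widetilde\Psi\circ\rho\circ B^{**}$ would be one of $\F(M)^{**}$ onto $\F(M)$. This is impossible by Step 3.\qed

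\section{Two byproducts of the proof}

Steps 2 and 3 above answer the separable case of Lindenstrauss's question.

\begin{corollary}
There is a separable Banach space with the AP which is not a Lipschitz retract of its bidual. One can take the free space over a countable subset of $\ell_2$.
\end{corollary}

By Theorem~\ref{thm:convex}, complementability for all convex subsets characterizes the spaces isomorphic to Hilbert spaces. Complementability for all subsets characterizes finite dimension.

\begin{corollary}
For a nonzero Banach space $X$ the following are equivalent.
\begin{enumerate}[$(i)$]
\item $\dim X<\infty$.
\item $\F(M)$ is complemented in its bidual for every nonempty $M\subset X$.
\item $\F(M)$ is a Lipschitz retract of its bidual for every nonempty $M\subset X$.
\item $\F(M)$ has the AP for every nonempty $M\subset X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:weak}, applied to $\overline M$, gives $(i)\Rightarrow(ii)$. The implication $(ii)\Rightarrow(iii)$ is trivial, and $(iii)\Rightarrow(i)$ follows from Theorem~\ref{thm:star}. Lancien and Perneck\'a~\cite{LP} proved that free spaces over subsets of $\R^n$ have the bounded approximation property, so $(i)\Rightarrow(iv)$. The converse is Theorem~\ref{thm:AP}.
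\end{proof}

\end{document}
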